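\documentclass[10pt]{article}
\usepackage{mathptmx}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\def\proof{\noindent{\bf Proof. }}
\def\fin{{$\hfill\square$}\medskip}
\def\Z{{\mathcal Z}}
\def\H{{\mathcal H}}
\def\N{{\mathcal N}}
\def\L{{\mathcal L}}
\def\G{{\mathcal G}}
\def\P{{\mathcal P}}
\def\S{{\mathcal S}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\rz{{\mathbb R}}
\def\la{{\langle}}
\def\ra{{\rangle}}
\def\Tr{{\rm Tr}}
\def\Op{{\rm Op}}
\def\d{{\rm d}}
\def\ba{{\bf a}}
\def\bb{{\bf b}}
\def\app{{\rm app}}

\begin{document}
\title{Mean field limit for Coulomb bosons in the semiclassical regime\\ and the Vlasov--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the many-body Schr\"odinger dynamics of bosons in $\rz^3$ with the exact Coulomb or Newton pair potential, when the number of particles $N$ tends to infinity and the Planck constant $\hbar=N^{-\alpha}$ tends to zero. For every $0<\alpha<1/2$ and a class of quasi-free initial states, the field operator is shown to follow the one-particle Schr\"odinger flow in the Vlasov--Poisson potential, on every bounded time interval. The occupation numbers, of order $N\hbar^3$, may tend to infinity. As a consequence, a typical pure condensate with random phases remains a condensate, and its phase-space distribution converges to the solution of the Vlasov--Poisson equation. The potential is not cut off and the data are not monokinetic.
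\end{abstract}

\section{Introduction}
For a fixed Planck constant, the mean field limit of bosons is well understood. It goes back to \cite{Hep} and \cite{GiVe} for coherent states. For factorized states the Coulomb potential was treated in \cite{EY}, and with rates in \cite{RoSc,KnPi}. In order to reach general states, Ammari and Nier \cite{AN1} introduced Wigner measures on the one-particle space. They proved that these measures are transported by the Hartree flow, in \cite{AN2} for bounded interactions and in \cite{AN3} for the Coulomb one.

A large system usually has a second small parameter, the effective Planck constant $\hbar$, and the expected limit is then the Vlasov equation. The quantitative estimates just quoted have constants which grow at least like $e^{Ct/\hbar}$, so they are void when $N$ is a power of $1/\hbar$. The joint limit is known for potentials with at least two bounded derivatives (see for example \cite{NaSe,Spo,GrMP,FGS,GMP}). For the Coulomb potential the closest results are the following two. Golse and Paul \cite{GoPa} treat monokinetic data, for which the limit is the pressureless Euler--Poisson system. Chong, Lafleche and Saffirio \cite{CLS} treat quasi-free states of fermions with $N\hbar^2\gg1$. They reach times of order one for $|x|^{-a}$ with $a<1/2$, but only times of order $\sqrt\hbar$ for $a=1$. For classical particles the three-dimensional problem is open without a cutoff \cite{LaPi}; the planar and sub-Coulomb cases were obtained recently in \cite{DuJa,NaNg}.

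\bigskip

Here the Vlasov--Poisson equation is derived from Coulomb bosons for $\hbar=N^{-\alpha}$, $0<\alpha<1/2$. This contains the quantum degenerate gas, $\alpha=1/3$, and the highly occupied gas, $\alpha<1/3$. The latter is the regime in which a self-gravitating condensate is used as a model of collisionless matter \cite{WiKa}. Bosons have no Pauli principle to prevent concentration at the singularity, and their exchange terms grow with the occupation numbers. We know of no earlier result for Coulomb bosons with non-monokinetic data and $N$ polynomial in $1/\hbar$.

The proof constructs an approximation in norm of the purified many-body state, and several of its tools are borrowed. The purification is that of Araki and Woods \cite{ArWo}; such representations were used for mean field problems in \cite{BJPSS,CLS,CDS}. The approximate state is an exponential, as in the coupled cluster method \cite{CoKu} and in Bogoliubov theory \cite{GMM,LNS}, and pairs of excitations are treated as bosons, as in \cite{BNPSS}. Three points make this work for the Coulomb potential.
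\begin{itemize}
\item A cancellation between the two copies of the system compensates for the occupation numbers (Lemma~\ref{vertex}).
\item The term which creates excitations has size $\hbar^{-1/2}$, but its time integral is only logarithmic. This is a velocity averaging effect \cite{GLPS}, proved with a multiplier in the spirit of \cite{JLT}.
\item The growth of the excitations is governed by the linear response of the gas, which is bounded uniformly in $\hbar$, as in the stability estimate of \cite{LaSa}.
\end{itemize}

Let $\Z=L^2(\rz^3)$ and let $\H$ be the symmetric Fock space over $\Z$, with canonical fields $a_x,a_x^*$. With $p=-i\hbar\nabla$, the Hamiltonian is
$$
H=\d\Gamma(p^2/2)+\frac1{2N}\iint V(x-y)\,a_x^*a_y^*a_ya_x\,dx\,dy,\qquad V(x)=\pm\frac1{|x|}.
$$
For both signs it is self-adjoint, sector by sector. The parameter $N\ge1$ will be the mean number of particles, and $1/N$ is the $\varepsilon$ of \cite{AN2}. We write $V=\int\hat V(k)e_k\,dk$, where $e_k(x)=e^{ik\cdot x}$ and $\hat V(k)=\pm(2\pi^2|k|^2)^{-1}$. The field operator and its evolution are
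$$
\ba:\Psi\mapsto(a_x\Psi)_{x\in\rz^3}\in\Z\otimes\H,\qquad \ba(t)=e^{itH/\hbar}\,\ba\,e^{-itH/\hbar}.
$$
The one-particle density matrix of $\Psi$ is the partial trace of $|\ba\Psi\ra\la\ba\Psi|$ over $\H$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$.

Points of the classical phase space are written $X=(x,\xi)\in\rz^6$. The class $S(\mu)$ consists of the symbols with $|\partial^\beta q|\le C_\beta\,\mu$ for all $\beta$, uniformly in all parameters, and $\Op(q)=q^{Weyl}(x,p)$. The Vlasov--Poisson equation reads
\begin{equation}\label{vp}
\partial_tf+\xi\cdot\nabla_xf-\nabla\Phi_t\cdot\nabla_\xi f=0,\qquad \Phi_t=V*\int f_t\,d\xi .
\end{equation}
Given a solution, $U_{t,t'}$ is the propagator of $i\hbar\partial_t\varphi=h_t\varphi$, where $h_t=p^2/2+\Phi_t$, and $U_t=U_{t,0}$.

\section{Results}
Fix $m\ge7$, $T>0$ and a solution $f$ of (\ref{vp}) with mass one such that
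$$
f_0=\sigma_0^2,\qquad 0\le\sigma_0\in S(\la X\ra^{-m}),\qquad \Phi\in C([0,T];C_b^\infty(\rz^3)).\eqno(H0)
$$
For such data the last condition holds for every $T$, by the global theory \cite{Pfa,LiPe,Hor} and differentiation of the characteristics. The size of the occupation numbers is $n=(2\pi\hbar)^3N$. When it is large we need a lower bound on the tails:
$$
\mbox{either $n$ stays bounded,\quad or\quad}\inf_X\,\la X\ra^m\sigma_0(X)>0.\eqno(H1)
$$
The initial state $\varrho$ is the gauge invariant quasi-free state on $\H$ with one-particle density matrix $\gamma_0=n\,\Op(\sigma_0)^2$. Note that $\Tr\,\gamma_0=N$. Set $\varrho(t)=e^{-itH/\hbar}\varrho\,e^{itH/\hbar}$ and
$$
\delta^2=\hbar+\frac1{N\hbar^2},\qquad R=1+n^{1/(2m)},\qquad \Lambda=R\,|\log\hbar| .
$$

\begin{thm}\label{main}
There is an absolute constant $c_0$ with the following property. Under $(H0)$ and $(H1)$, there is $C$ such that for $N\ge1$, $0<\hbar\le1/e$ and $t\in[0,T]$,
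\begin{equation}\label{field}
\frac1N\,\big\|\big(\ba(t)-U_t\,\ba\big)\varrho^{1/2}\big\|_2^2\le C\Lambda^{c_0}\delta^2,
\end{equation}
and, for every self-adjoint operator $A$ on $\Z$ with $\|A\|\le1$,
\begin{equation}\label{conc}
\Tr\Big[\varrho(t)\,\Big|\frac1N\d\Gamma(A)-(2\pi\hbar)^3\,\Tr[A\,\Op(f_t)]\Big|\Big]\le C\Lambda^{c_0}\delta^2 .
\end{equation}
\end{thm}

\begin{remark}
For $\hbar=N^{-\alpha}$ the right-hand side tends to zero if $1/3\le\alpha<1/2$. It also does if $0<\alpha<1/3$ and $2m>c_0(\alpha^{-1}-3)$. By (\ref{conc}), the normalized one-particle density matrix of $\varrho(t)$ is then close to $(2\pi\hbar)^3\Op(f_t)$ in trace norm. For a real $q\in S(1)$, the observable $N^{-1}\d\Gamma(\Op(q))$ converges in probability to $\int qf_t\,dX$.
\end{remark}

Both left-hand sides are linear and positive in $\varrho$. The theorem therefore holds on average for every decomposition of $\varrho$ into pure states. Let $\mu_\hbar$ be the centered circular Gaussian measure on $\Z$ with covariance $(2\pi\hbar)^3\Op(\sigma_0)^2$. Let $\Omega_\varphi$ be the coherent state with $a_x\Omega_\varphi=\sqrt N\varphi(x)\Omega_\varphi$, and let $N\gamma_\varphi(t)$ be the one-particle density matrix of $e^{-itH/\hbar}\Omega_\varphi$.

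\begin{cor}\label{cond}
Assume $(H0)$ and $(H1)$, and set $\varphi_t=U_t\varphi$. For $t\in[0,T]$ and real $q\in S(1)$,
\begin{align*}
\int\big\|\gamma_\varphi(t)-|\varphi_t\ra\la\varphi_t|\,\big\|_1\,d\mu_\hbar(\varphi)&\le C\Lambda^{c_0/2}\delta,\\
\int\Big|\Tr[\Op(q)\gamma_\varphi(t)]-\int qf_t\,dX\Big|\,d\mu_\hbar(\varphi)&\le C_q\Lambda^{c_0}\delta^2 .
\end{align*}
\end{cor}
\proof
One has $\varrho=\int|\Omega_\varphi\ra\la\Omega_\varphi|\,d\mu_\hbar$, since both sides have the same characteristic function. The operators $N\gamma_\varphi(t)$ and $N|\varphi_t\ra\la\varphi_t|$ are the partial traces associated with the vectors $\ba(t)\Omega_\varphi$ and $U_t\ba\,\Omega_\varphi$. Both vectors have norm $\sqrt N\|\varphi\|$. The first integrand is thus at most $2\|\varphi\|N^{-1/2}\|(\ba(t)-U_t\ba)\Omega_\varphi\|$. Now use the Cauchy--Schwarz inequality, $\int\|\varphi\|^2d\mu_\hbar=1$ and (\ref{field}). The second bound follows from (\ref{conc}).
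\fin

\begin{remark}
The term $1/(N\hbar^2)$ is the square of the phase produced by the shot noise $N^{-1/2}$ of the potential. One therefore expects condensation to be lost when $N\hbar^2$ stays bounded, while the Vlasov--Poisson limit should persist. Neither statement is proved here. For $N$ larger than every power of $1/\hbar$ the theorem gives nothing, because of the factor $R$.
\end{remark}

\section{One-particle estimates}
Constants $C$ may depend on $f$, $T$, $m$ and the bound in $(H1)$. We write $A\preceq B$ for $A\le C\Lambda^cB$, where $c$ is an absolute constant. The left-hand sides in Thm.~\ref{main} are bounded, so we may assume
\begin{equation}\label{small}
C_1\Lambda^{c_1}\delta\le1,
\end{equation}
with $C_1$ and the absolute constant $c_1$ as large as needed. In particular $\hbar$ is small. Set $s=1+\sqrt n$. Then $s/(\sqrt N\hbar)\le C\delta$, and $\sqrt n\,\hbar^{-3/2}$ is a constant times $\sqrt N$.

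We use the standard calculus for order functions \cite{DiSj,Zwo}. A product of elements of $\Op S(\mu_1)$ and $\Op S(\mu_2)$ lies in $\Op S(\mu_1\mu_2)$, and their commutator gains a factor $\hbar$. Elements of $\Op S(1)$ are bounded, and $\|\Op(q)\|_2=(2\pi\hbar)^{-3/2}\|q\|_{L^2}$. For small $\hbar$, an elliptic element of $\Op S(\mu)$ has its inverse in $\Op S(1/\mu)$. The bounds depend only on the seminorms, the ellipticity constant and the constants in $\mu(X)\le C\la X-X'\ra^{C}\mu(X')$. These last constants are uniform for
$$
\nu=\sqrt n\,\la X\ra^{-m},\qquad \omega=1+\nu
$$
and for their translates. Define
$$
v_t=\sqrt n\,U_t\Op(\sigma_0)U_t^*,\qquad\gamma_t=v_t^2,\qquad u_t=(1+v_t^2)^{1/2},\qquad E_t=u_t+v_t,
$$
so that $E_t^{-1}=u_t-v_t$. The index $t$ is often omitted.

\begin{lem}\label{symb}
Uniformly on $[0,T]$, one has $\|\la p\ra^rU_{t,t'}\la p\ra^{-r}\|\le C$ for $0\le r\le2$, and
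$$
v,\ E-1\in\Op S(\nu),\qquad u\in\Op S(\omega),\qquad E^{-1}\in\Op S(1/\omega),
$$
$$
\gamma_t-n\,\Op(f_t)\in n\hbar^2\,\Op S(\la X\ra^{-2m}).
$$
\end{lem}
\proof
Let $W=\la p\ra^r$ or $W=\Op(\la X\ra^m)$. Then $\hbar^{-1}[h_t,W]W^{-1}$ is bounded, so Gronwall's lemma bounds $WU_{t,t'}W^{-1}$.

Conjugation by $U_{t,t'}$ preserves $\Op S(\la X\ra^{-m})$. This is Egorov's theorem, and we recall the argument. If $Z_t$ solves the Heisenberg equation, then $\hbar^{-1}[x,Z_t]$ and $\hbar^{-1}[p,Z_t]$ solve it with the sources $\hbar^{-1}[p,Z_t]$ and $-\hbar^{-1}[\nabla\Phi_t,Z_t]$. The last one is an integral of $e_{\theta k}\,\hbar^{-1}[x,Z_t]\,e_{(1-\theta)k}$, $0\le\theta\le1$, against the Fourier transform of $\nabla^2\Phi_t$, which decays rapidly. By induction and Gronwall's lemma, $\Op(\la X\ra^m)$ times any $j$-fold commutator of $Z_t$ with $x,p$ is $O(\hbar^j)$. Beals' criterion \cite[Thm.~8.3]{Zwo} gives the claim.

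The classical flow has bounded derivatives and preserves $\la X\ra$ up to constants. Hence the transported symbol $\sigma_t=\sqrt{f_t}$ belongs to $S(\la X\ra^{-m})$, and $\Op(\sigma_t)$ solves the Heisenberg equation up to an element of $\hbar^2\Op S(\la X\ra^{-m})$. Duhamel's formula gives $v_t-\sqrt n\,\Op(\sigma_t)\in\hbar^2\Op S(\nu)$, and the statement on $\gamma_t$ follows.

By $(H1)$, $1+\sqrt n\,\sigma_t\ge\omega/C$. So $1+v^2+\tau^2$ is elliptic in $\Op S(\omega^2+\tau^2)$, uniformly in $\tau\geq0$. The formula
$$
u=\frac2\pi\int_0^\infty(1+v^2)(1+v^2+\tau^2)^{-1}d\tau
$$
shows that $u\in\Op S(\omega)$, with principal symbol $(1+nf_t)^{1/2}$. Then $E$ and $1+u$ are elliptic in $\Op S(\omega)$. Finally $E-1=v+v^2(1+u)^{-1}$.
\fin

For an operator $g$ on $\Z$, define the four \emph{vertices}
$$
P^\pm(g)=ugv\pm vgu,\qquad D^\pm(g)=ugu\pm vgv .
$$
The large factors cancel in the two with a minus sign:
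\begin{equation}\label{cancel}
2P^-(g)=E^{-1}[g,E]+[g,E]E^{-1},\qquad 2D^-(g)=EgE^{-1}+E^{-1}gE .
\end{equation}
Let $X_\pm=(x,\xi\pm\hbar k/2)$ and $\vartheta_k=\la X_+\ra^{-6}+\la X_-\ra^{-6}$. A family $A_k=\Op(e^{ik\cdot x}q_k)$, possibly depending on $t$, is said to be \emph{of type D} if $q_k\in S(1)$. It is \emph{of type P} if $q_k\in S(\vartheta_k)$. Type P implies type D.

\begin{lem}\label{vertex}
Let $w_k=\min(\la\hbar k\ra^m/s,1)$. The families
$$
\frac{w_k}{\sqrt n}\,P^+(e_k)\quad\mbox{and}\quad\frac{P^-(e_k)}{R^6\sqrt n\,w_k\min(1,\hbar|k|)}
$$
are of type P. The families $s^{-1}w_kD^+(e_k)$ and $(sw_k)^{-1}D^-(e_k)$ are of type D.
\end{lem}
\proof
One has $\Op(q)e_k\Op(q')=\Op(e^{ik\cdot x}q'')$, where $q''$ is the Moyal product of $q(X_+)$ and $q'(X_-)$. Let $\omega_{\max}$, $\omega_{\min}$ and $\nu_{\max}$ denote the larger or smaller of the values at $X_\pm$. One of the points $X_\pm$ has modulus at least $\hbar|k|/2$, and $1\le\omega\le s$. Therefore
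$$
\omega_{\min}\le C/w_k,\qquad\omega_{\max}\le Csw_k\,\omega_{\min}.
$$
The symbols $q''$ for $P^+$, $D^+$ and $D^-$ lie in $S(\nu_{\max}\omega_{\min})$, $S(\omega_{\max}\omega_{\min})$ and $S(\omega_{\max}/\omega_{\min})$ respectively. This proves three of the claims.

The commutator $[e_k,E]$ involves the difference of the symbol of $E-1$ at $X_-$ and $X_+$. By (\ref{cancel}), the symbol for $P^-$ lies in $S(\min(1,\hbar|k|)\,\nu_{\max}/\omega_{\min})$. Now $\nu_{\max}/\omega_{\min}\le Csw_k\,\nu_{\max}/\omega_{\max}$, and
\begin{equation}\label{tail}
\nu/\omega\le\min(1,\nu)\le CR^6s^{-1}\sqrt n\,\la X\ra^{-6}.
\end{equation}
For $n\ge1$, the last inequality follows from $\min(1,\nu)\le\nu^{6/m}$.
\fin

For $\lambda\in2^{\mathbb Z}$, let $I_\lambda=\{\lambda\le|k|<2\lambda\}$.

\begin{lem}\label{est}\ \\
(i) If $A_k$ is of type D and $0\le r\le5/4$, then
$$
\Big\|\int_{I_\lambda}A_k\la p\ra^{-2r}A_k^*\,dk\Big\|\le C\lambda^3\la\hbar\lambda\ra^{-2r}.
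$$
The same holds for the adjoint, transposed and complex conjugate families.\\
(ii) If $A_k$ is of type P and $0\le r\le2$, then
$$
\|\la p\ra^rA_k\|_2+\|A_k\la p\ra^r\|_2\le C\hbar^{-3/2}\la\hbar k\ra^r,\qquad
\Big\|\int g(k)A_k\,dk\Big\|_2\le C\hbar^{-3/2}\|g\|_{L^2}.
$$
If $g$ is supported in $I_\lambda$, the last bound may be multiplied by $\min(1,\lambda^{3/2})$.\\
(iii) If $A_{t,k}$ is of type P and $\lambda\ge1$, then
$$
\Big\|\int_0^T\!\!\int_{I_\lambda}g(t,k)\,U_t^*A_{t,k}U_t\,dk\,dt\Big\|_2\le C\hbar^{-3/2}\lambda^{-1/2}\|g\|_{L^2([0,T]\times I_\lambda)} .
$$
\end{lem}
\proof
(i) The operator $\la p-\hbar k\ra^rA_k\la p\ra^{-r}$ is bounded by the calculus. The integrand is thus at most $C\la p-\hbar k\ra^{-2r}$, and $2r<3$. The other families are also of type D, up to $k\mapsto-k$.

(ii) The first bound follows from the calculus, and the factor $\lambda^{3/2}$ from the first bound and the Cauchy--Schwarz inequality. Integration by parts in $x$ gives
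$$
\Big|\int e^{i(k-k')\cdot x}q_k\overline{q_{k'}}\,dX\Big|\le C\la k-k'\ra^{-4},
$$
and Schur's test proves the second bound. This uses only the $L^2$ norms of $\partial_x^\beta q_k$, $|\beta|\le4$.

(iii) We argue by duality. Let $Z$ be Hilbert--Schmidt, and let $z_t(x,\eta)$ be the kernel of $U_tZU_t^*$ at $(x+\hbar\eta/2,x-\hbar\eta/2)$. Up to a constant, this is the Fourier transform in $\xi$ of the Weyl symbol. With $D=-i\nabla$,
$$
i\partial_tz=(D_x\cdot D_\eta+\mathcal V)z,\qquad\mathcal V=\hbar^{-1}\big(\Phi_t(x+\hbar\eta/2)-\Phi_t(x-\hbar\eta/2)\big),
$$
and $|\nabla_x\mathcal V|\le C|\eta|$. Take $\chi\in C_c^\infty(\rz^3\setminus0)$ equal to $1$ for $1/2\le|k|\le4$, and $\psi\in C_c^\infty(\rz^3)$ equal to $1$ on the unit ball, both with values in $[0,1]$. The multiplier
$$
\mathcal M=\chi(D_x/\lambda)^2\,\psi(\eta/\lambda)\,\frac{D_x\cdot\eta}{\lambda\la\eta\ra}
$$
is bounded. For fixed $\eta$ it is a convolution at scale $1/\lambda$, and it vanishes unless $|\eta|\le C\lambda$. Hence $\|[\mathcal V,\mathcal M]\|\le C$. Moreover
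$$
i[D_x\cdot D_\eta,\mathcal M]=D_x\cdot\nabla_\eta\mathcal M\ge C^{-1}\lambda\,\chi(D_x/\lambda)^2\la\eta\ra^{-3}-C,
$$
where $\psi$ was removed by using $\lambda\la\eta\ra^{-3}\le1$ for $|\eta|\ge\lambda$. Integrating $\frac d{dt}\la z_t,\mathcal Mz_t\ra$, first for smooth $z_0$, gives
$$
\int_0^T\|\la\eta\ra^{-3/2}\chi(D_x/\lambda)z_t\|_{L^2}^2\,dt\le C\lambda^{-1}\|z_0\|_{L^2}^2 .
$$
Let $q_t=\int_{I_\lambda}g(t,k)e^{ik\cdot x}q_{t,k}\,dk$. Apply the Schur argument of (ii) to the $\xi$-derivatives of $q_{t,k}$ and to $(1-\chi((k+D_x)/\lambda))q_{t,k}$. It gives
$$
\|\la D_\xi\ra^2q_t\|_{L^2}+\lambda\|(1-\chi(D_x/\lambda))q_t\|_{L^2}\le C\|g(t)\|_{L^2}.
$$
Pairing $q_t$ with the symbol of $U_tZU_t^*$ and integrating in $t$ proves (iii).
\fin

\section{The fluctuation dynamics}
On $\H\otimes\H$, let $b_x=a_x\otimes1$ and $c_x=1\otimes a_x$. Let $\Omega$ be the vacuum, $\N$ the total number of quanta, and $\L=\hbar^{-1}(H\otimes1-1\otimes H)$. For an operator $A$ with kernel $A(x,y)$, set
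\begin{gather*}
B^*[A]=\iint A(x,y)\,b_x^*c_y^*,\qquad B[A]=\iint A(x,y)\,c_xb_y,\\
d_b[A]=\iint A(x,y)\,b_x^*b_y,\qquad d_c[A]=\iint A(x,y)\,c_y^*c_x .
\end{gather*}
With $\theta_t=\sinh^{-1}v_t$, the Bogoliubov transformation $\T_t=\exp(B^*[\theta_t]-B[\theta_t])$ satisfies
\begin{equation}\label{bog}
\T_t^*b\,\T_t=u_tb+v_tc^*,\qquad\T_t^*c^*\T_t=v_tb+u_tc^* .
\end{equation}
The first marginal of $\T_0\Omega$ is $\varrho$, so that of $\Psi_t=e^{-it\L}\T_0\Omega$ is $\varrho(t)$. With $\U_t=\Gamma(U_t)\otimes\Gamma(\overline{U_t})$, one has $\T_t\U_t=\U_t\T_0$.

Write $\tilde A=U_t^*AU_t$ and
$$
\rho^\pm(g)=B^*[\tilde P^\pm(g)]\pm B[\tilde P^\pm(g)]+d_b[\tilde D^\pm(g)]\pm d_c[\tilde D^\pm(g)].
$$
For real multiplication operators $g$, these are the sum and the difference of $\d\Gamma(g)\otimes1$ and $1\otimes\d\Gamma(g)$, conjugated by $\T_t\U_t$ and normally ordered. Apply Wick's theorem to the interaction in both copies. The constants cancel, and the difference of the two quartic terms factorizes. One obtains
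$$
(\L-i\partial_t)\,\T_t\U_t\,\Xi_t=\T_t\U_t\,(\G_t-i\partial_t)\,\Xi_t,
$$
where
\begin{equation}\label{gen}
\G_t=\frac1{2N\hbar}\int\hat V(k):\!\rho^+(e_k)\rho^-(e_{-k})\!:dk+\frac1\hbar\,\rho^-(\mathcal R_t),
\end{equation}
$$
\mathcal R_t=\frac1N\,V*\gamma_t(\cdot,\cdot)-\Phi_t+\frac1N\int\hat V(k)\,e_k\gamma_te_{-k}\,dk .
$$
Here $\gamma_t(\cdot,\cdot)$ is the diagonal of the kernel. The integrals are limits of integrals over $|k|\le\lambda$. The convergence follows from the bounds below and from the convergence of the truncated potentials to $V$ in $L^2+L^\infty$.

The variables of the kernel of a Wick monomial are called its \emph{legs}. A quartic kernel has two \emph{pairs} of legs, $(1,2)$ and $(3,4)$, one for each vertex. We identify it with an operator on the space $\P$ of Hilbert--Schmidt operators, through $(A\otimes A')A''=\Tr[A'A'']\,A$. From now on $r=1+1/|\log\hbar|$. Besides $\|F\|$ and $\|F\|_2$, three norms of such a kernel $F$ are needed:
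\begin{itemize}
\item $\|F\|_{2,r}$ is the largest Hilbert--Schmidt norm obtained by applying $\la p\ra^r$ to one leg.
\item $|F|_j$ is the norm of $F$ as an operator from leg $j$ to the three others, and $|F|=\max_j|F|_j$.
\item $\|F\|_\times$ is the largest norm of $F$ as an operator from two legs lying in different pairs to the two others, with $\la p\ra^{-r}$ inserted on one of the two input legs.
\end{itemize}
Two elementary facts will be used repeatedly. First, contracting $F$ with a Hilbert--Schmidt kernel $F'$ gives a kernel with Hilbert--Schmidt norm at most $\|F'\|_2$ times the norm of $F$ as an operator on the contracted legs. Second, a monomial with $j$ legs is bounded by $C(\N+1)^{j/2}$ times the norm of its kernel as an operator from the annihilation legs to the creation legs.

Let $(A_\alpha)$ be an orthonormal basis of $\P$ made of self-adjoint operators, and let $B_\alpha^*=B^*[A_\alpha]$, $B_\alpha=B[A_\alpha]$. Define
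$$
K_\lambda=\frac1{iN\hbar}\int_{I_\lambda}\hat V(k)\,\tilde P^-(e_{-k})\otimes\tilde P^+(e_k)\,dk,\qquad
K=\sum_{\lambda\le\hbar^{-3}}K_\lambda,\qquad K^\flat=\sum_{\lambda\le\hbar^{-1}}K_\lambda .
$$
Since $P^\pm(e_k)^*=\pm P^\pm(e_{-k})$, their matrices in this basis are real. Write $\G_t=\mathcal Q_t+\G'_t$, with
$$
\mathcal Q_t=\frac i2\sum_{\alpha,\beta}K_{\alpha\beta}(t):\!(B_\alpha^*-B_\alpha)(B_\beta^*+B_\beta)\!: .
$$

\begin{lem}\label{sizes}\ \\
(i) $\|K\|\preceq1$, \ $\|K\|_2+\|K^\flat\|_{2,r}\preceq\hbar^{-1/2}$, \ and \ $|K|+\|K\|_\times+\|K-K^\flat\|\preceq\hbar$.\\
(ii) The integral $G_{t,t'}=\int_{t'}^tK(\tau)\,d\tau$ satisfies $\|G_{t,t'}\|_{2,r}\preceq1$.\\
(iii) $\G_t'$ is a sum of a bounded number of monomials with at most four legs. Their kernels have norm $\preceq\delta$ as operators from the annihilation legs to the creation legs, provided that $\la p\ra^{-r}$ is inserted on one annihilation leg when there are two legs of each kind.
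\end{lem}
\proof
Every quartic term of (\ref{gen}) contains one plus vertex and one minus vertex, so the factors $w_k$ of Lemma~\ref{vertex} cancel. By Lemma~\ref{symb}, the conjugation by $U_t$ changes our norms only by constants.

For a family $A_k$ on $I_\lambda$, let $\pi(A)$ be the norm of $g\mapsto\int gA_k\,dk$ from $L^2(I_\lambda)$ to $\P$. The kernel $F=\int A_k\otimes A_k'\,dk$ factorizes through $L^2(I_\lambda)$. Hence
$$
\|F\|\le\pi(A)\pi(A'),\quad\|F\|_2\le\pi(A)\Big(\int\|A_k'\|_2^2\Big)^{1/2},\quad|F|_2\le\Big\|\int A_k^*A_k\Big\|^{1/2}\pi(A').
$$
As an operator on $\Z\otimes\Z$, it has norm at most
\begin{equation}\label{cs}
\Big\|\int A_kA_k^*\Big\|^{1/2}\,\Big\|\int A_k'^*A_k'\Big\|^{1/2}.
\end{equation}
The vertices may be transposed or exchanged in these inequalities.

(i) With $\mu_\lambda=\min(1,\hbar\lambda)$, Lemmas~\ref{vertex} and \ref{est} give
\begin{gather*}
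\|K_\lambda\|\preceq\min(\lambda^{-1},\lambda^2),\qquad\|K_\lambda\|_2\preceq\mu_\lambda\hbar^{-1}\lambda^{-1/2},\\
|K_\lambda|\preceq\mu_\lambda\hbar^{1/2}\lambda^{-1/2},\qquad\|K_\lambda\|_\times\preceq\hbar^2\lambda\la\hbar\lambda\ra^{-r}.
\end{gather*}
They also give $\|K_\lambda\|_{2,r}\preceq\lambda^{1/2}$ for $\lambda\le1/\hbar$. Now sum over $\lambda$, using $\sum_\lambda\hbar\lambda\la\hbar\lambda\ra^{-r}\le C|\log\hbar|$.

(ii) The terms with $\lambda<1$ are summable by the last bound. For $\lambda\ge1$, factorize through $L^2([t',t]\times I_\lambda)$. Estimate the vertex carrying the weight in Hilbert--Schmidt norm, and the other one by Lemma~\ref{est}(iii). This gives
$$
\Big\|\int_{t'}^tK_\lambda\Big\|_{2,r}\preceq\frac{\mu_\lambda}{\hbar\lambda^2}\,\lambda^{-1/2}\,\lambda^{3/2}\la\hbar\lambda\ra^r\le C\la\hbar\lambda\ra^{r-1}.
$$
The right-hand side is bounded for $\lambda\le\hbar^{-3}$, and there are $O(|\log\hbar|)$ such values of $\lambda\geq1$.

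(iii) The terms with two $P$ vertices and $\lambda>\hbar^{-3}$ have Hilbert--Schmidt norm $\preceq\hbar^{1/2}$. In a term with one $P$ and one $D$, one leg of $D$ is of the opposite kind to the three other legs. The norm is
$$
\preceq\sum_\lambda\frac{s\lambda^{3/2}\sqrt N\min(1,\lambda^{3/2})}{N\hbar\lambda^2}\preceq\delta .
$$
For two $D$ vertices, (\ref{cs}) gives the bound $s^2(N\hbar)^{-1}\sum_\lambda\lambda\la\hbar\lambda\ra^{-r}\preceq\delta^2$.

It remains to treat $\mathcal R$. By Lemma~\ref{symb}, its first two terms add up to an element of $\hbar^2C_b^\infty$. The third one has the symbol $N^{-1}\int\hat V(k)\gamma_t(x,\xi-\hbar k)\,dk$, which lies in $n(N\hbar)^{-1}S(1)$. Thus $\mathcal R\in\hbar^2\Op S(1)$. By (\ref{cancel}), $\|D^-(\mathcal R)\|\le C\hbar^2$ and $P^-(\mathcal R)\in\hbar^3\Op S(\nu/\omega)$. By (\ref{tail}), $\hbar^{-1}\|P^-(\mathcal R)\|_2\preceq\hbar^{1/2}$.
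\fin

If the $B_\alpha$ satisfied the canonical commutation relations, $\mathcal Q_t$ would implement the real linear flow
$$
\partial_tL_{t,t'}=K(t)L_{t,t'},\qquad L_{t',t'}=1 .
$$
This suggests the following definition, in which $L=L_{t,0}$:
$$
\kappa_t=(LL^T-1)(LL^T+1)^{-1}.
$$
The operator $\kappa_t$ is real and symmetric, $\kappa_0=0$, and differentiation gives
\begin{equation}\label{ric}
2\dot\kappa=(1-\kappa)K(1+\kappa)+(1+\kappa)K^T(1-\kappa).
\end{equation}

\begin{lem}\label{kappa}
One has $\|\kappa\|<1$, \ $(1-\|\kappa\|^2)^{-1}+\|\kappa\|_{2,r}\preceq1$ \ and \ $|\kappa|+\|\kappa\|_\times\preceq\hbar$.
\end{lem}
\proof
We first show that $\|L_{t,t'}\|\preceq1$ for all $t,t'\in[0,T]$. Gronwall's lemma cannot be applied directly, because $\|K\|$ may be a power of $R$. Let $I^\flat=\bigcup_{\lambda\le1/\hbar}I_\lambda$. On this set $w_k$ is comparable to $1/s$. Write $K^\flat(t)=J_t^-J_t^+$, where
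$$
(J_t^+A)(k)=\frac1N\Tr[A\tilde P^+(e_k)],\qquad J_t^-g=\frac1{i\hbar}\int_{I^\flat}\hat V(k)g(k)\tilde P^-(e_{-k})\,dk
$$
act between $\P$ and $L^2(I^\flat)$. Use Lemma~\ref{est}(ii) and $\sum_\lambda\min(\lambda^{-1},\lambda^{1/2})<\infty$. They give $\|J^+\|\le Cs/\sqrt N$ and $\|J^-\|\preceq\sqrt N/s$.

The product in the opposite order is bounded without any loss. Indeed $u^2=1+v^2$ implies $\Tr[P^-(g')P^+(g)]=\Tr[g\,[g',\gamma]]$. Therefore
$$
(J_t^+J_\tau^-g)(k)=\Tr[e_kU_{t,\tau}YU_{t,\tau}^*],\qquad Y=\frac1{iN\hbar}\int_{I^\flat}\hat V(k')g(k')\,[e_{-k'},\gamma_\tau]\,dk' .
$$
On $I^\flat$, the family $(n\hbar|k|)^{-1}\la p\ra^2[e_k,\gamma_\tau]$ is of type P. The same dyadic sum gives $\|\la p\ra^2Y\|_2\le C\hbar^{3/2}\|g\|_{L^2}$. Since $\|\phi(x)\la p\ra^{-2}\|_2=C\hbar^{-3/2}\|\phi\|_{L^2}$, duality and Lemma~\ref{symb} yield $\|J_t^+J_\tau^-\|\le C$.

Let $L^\flat$ be the flow of $K^\flat$. Then $y(t)=J_t^+L_{t,t'}^\flat A$ solves
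$$
y(t)=J_t^+A+\int_{t'}^tJ_t^+J_\tau^-y(\tau)\,d\tau .
$$
Gronwall's lemma gives $\|y\|\le CsN^{-1/2}\|A\|_2$, and hence $\|L^\flat_{t,t'}\|\preceq1$. By (\ref{small}), the perturbation $\|K-K^\flat\|\preceq\hbar$ changes this bound by at most a factor $2$. The first two claims on $\|\kappa\|$ follow from $1-\kappa^2\ge(\|L\|^2+\|L^{-1}\|^2)^{-1}$.

For a product of operators on $\P$ and $j\in\{1,2\}$, one has
$$
|FF'|_j\le|F|_j\|F'\|,\qquad\|\la p\ra_j^rFF'\|_2\le\|\la p\ra_j^rF\|_2\|F'\|,
$$
and symmetrically for $j\in\{3,4\}$. Moreover (\ref{cs}), with the sum over $\alpha$ in place of the integral, gives
$$
\|FF'\|_\times\le\max_{j\le2}|F|_j\,\max_{j\ge3}|F'|_j .
$$
Integration by parts gives two expressions for $\ell_t=L_{t,0}-1$:
$$
\ell_t=G_{t,0}+\int_0^tG_{t,\tau}K(\tau)(1+\ell_\tau)\,d\tau=G_{t,0}+\int_0^tL_{t,\tau}K(\tau)G_{\tau,0}\,d\tau .
$$
Use the first for the legs $1,2$ and the second for the legs $3,4$. Lemma~\ref{sizes} then gives $\|\ell\|_{2,r}\preceq1$ and $|\ell|\preceq\hbar$. With these bounds, the first expression gives $\|\ell\|_\times\preceq\hbar$. The same three bounds pass to $F=LL^T-1=\ell+\ell^T+\ell\ell^T$. They then pass to
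$$
\kappa=F(2+F)^{-1}=(2+F)^{-1}F=\tfrac12F-\tfrac12F(2+F)^{-1}F,
$$
because $\|(2+F)^{-1}\|\le1$.
\fin

\section{Proof of Thm.~\ref{main}}
Set
$$
\S=\frac12\sum_{\alpha,\beta}\kappa_{\alpha\beta}B_\alpha^*B_\beta^*,\qquad\phi_j=\frac{\S^j\Omega}{j!},\qquad\Theta=\sum_{j\ge0}\phi_j .
$$
The vector $\phi_j$ has $4j$ quanta. The series $\Theta$ is formal, and identities involving it are understood sector by sector.

\begin{lem}\label{decay}
There is an integer $M\preceq1$, independent of $t$, such that $\Theta_M=\sum_{j\le M}\phi_j$ satisfies $\|\phi_j\|\le\hbar\|\Theta_M\|$ for $M-3\le j\le M+1$.
\end{lem}
\proof
Let $\mathcal K_l$ be the sector with $l$ quanta of each kind. We only consider $l\preceq1$. Let
$$
\mathcal B=\sum(\kappa^2)_{\alpha\beta}B_\alpha^*B_\beta\ge0,
$$
and let $x_l$ be its norm on $\mathcal K_l$. Normal ordering gives
$$
\mathcal B^2=\sum(\kappa^2)_{\alpha\beta}B_\alpha^*\,\mathcal B\,B_\beta+\sum(\kappa^4)_{\alpha\beta}B_\alpha^*B_\beta+\mathcal B' .
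$$
Here $\mathcal B'$ collects the contractions of a single leg, whose kernels have Hilbert--Schmidt norm at most $|\kappa^2|\,\|\kappa^2\|_2\preceq\hbar$. On $\mathcal K_l$, the first two terms are at most $(x_{l-1}+\|\kappa\|^2)\mathcal B$. Thus
$$
x_l^2\le(x_{l-1}+\|\kappa\|^2)x_l+\epsilon\,l^3,\qquad\epsilon\preceq\hbar .
$$
It follows that $x_l\le x_{l-1}+\|\kappa\|^2+(\epsilon l^3)^{1/2}$. By (\ref{small}), $x_l\le l\|\kappa\|^2+1$.

Next put $\S^*\S$ in normal order. The term without contraction is $\S\S^*$. The contractions of a pair with a pair give $\mathcal B$, and the complete contractions are bounded by $C\|\kappa\|_2^2$. In every other term, either one or three legs are contracted, or two legs lying in different pairs of one of the kernels are. These kernels have Hilbert--Schmidt norm at most $(|\kappa|+\|\kappa\|_\times)\|\kappa\|_{2,r}\preceq\hbar$.

Let $y_j$ be the squared norm of $\S$ on $\mathcal K_{2j}$, with $y_{-1}=0$. We have shown that
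$$
y_j\le y_{j-1}+2j\|\kappa\|^2+C(1+\|\kappa\|_2^2).
$$
Summing over $j$,
$$
\|\phi_{j+1}\|^2\le\frac{y_j}{(j+1)^2}\|\phi_j\|^2\le\Big(\|\kappa\|^2+\frac{C(1+\|\kappa\|_2^2)}{j+1}\Big)\|\phi_j\|^2 .
$$
Let $\beta=\inf_t(1-\|\kappa_t\|^2)$. By Lemma~\ref{kappa}, $\beta^{-1}\preceq1$, and there is $j_0\preceq1$ beyond which the last factor is at most $1-\beta/2$. Take $M=j_0+3+\lceil4\beta^{-1}|\log\hbar|\rceil$ and use $\|\phi_{j_0}\|\le\|\Theta_M\|$.
\fin

\begin{lem}\label{resid}
One has $(\G_t-i\partial_t)\Theta=(\zeta_t+\mathcal E_t)\Theta$. Here $\zeta_t\in\mathbb C$, and $\mathcal E_t$ is a sum of a bounded number of pure creation monomials, with at most $12$ legs and kernels of Hilbert--Schmidt norm $\preceq\delta$.
\end{lem}
\proof
Let $\mathcal O$ be a monomial of $\G_t$, and commute its annihilation operators through $e^{\S}$. Then $\mathcal O\Theta$ is a sum of creation monomials applied to $\Theta$. Each of them is obtained by partitioning the annihilation legs of $\mathcal O$ into blocks, and contracting each block with legs of its own copy of $\kappa$. For the monomials of $\G'_t$, the resulting kernels are $\preceq\delta$ by Lemma~\ref{sizes}(iii) and $\|\kappa\|_{2,r}\preceq1$.

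Consider now $\mathcal Q_t$. The terms with a block of four legs are scalars, and their sum defines $\zeta_t$. A block of three legs comes with a block of one leg. If a block of one of the following kinds is present, we contract it first.
\begin{itemize}
\item A single leg. The result has Hilbert--Schmidt norm at most $|K|\,\|\kappa\|_2\preceq\hbar$.
\item Two legs lying in different pairs of $K$. The bound is $\|K\|_\times\|\kappa\|_{2,r}\preceq\hbar$.
\item A pair of $K$, contracted with two legs lying in different pairs of $\kappa$. The bound is
$$
\|K^\flat\|_{2,r}\|\kappa\|_\times+\|K-K^\flat\|\,\|\kappa\|_2\preceq\hbar^{1/2}.
$$
\end{itemize}
Each further contraction costs a factor $\|\kappa\|_2\preceq1$, so all these terms go into $\mathcal E_t$.

In the remaining terms, every block is a pair of $K$ contracted with a pair of $\kappa$. This amounts to replacing $B_\alpha$ by $\sum_\beta\kappa_{\alpha\beta}B_\beta^*$. Their sum is
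$$
\frac i2\sum_{\alpha,\beta}\big((1-\kappa)K(1+\kappa)\big)_{\alpha\beta}B_\alpha^*B_\beta^*,
$$
which equals $i\dot\S$ by (\ref{ric}). It cancels with $i\partial_t\Theta=i\dot\S\Theta$.
\fin

\begin{prop}\label{norm}
Let $\Xi_t=\exp(-i\int_0^t\zeta_\tau\,d\tau)\,\Theta_M(t)$ and $\Psi_t^\app=\T_t\U_t\Xi_t$. The residual $e_t=(\L-i\partial_t)\Psi^\app_t$ and the error satisfy
$$
\|e_t\|+\|\Psi_t-\Psi_t^\app\|\preceq\delta .
$$
Moreover $\|d_b[\la p\ra^2]^{1/2}\Xi_t\|\preceq1$.
\end{prop}
\proof
For fixed $N$ and $\hbar$, the kernel $K$ involves only bounded frequencies. Hence $\kappa_t$ and $\dot\kappa_t$ are Hilbert--Schmidt, continuously in $t$, with the weight $\la p\ra^2$ on any leg. The operator $\la p\ra^2v_t$ is also Hilbert--Schmidt. So $\Psi_t^\app$ lies in the domain of $\N^j(d_b+d_c)[\la p\ra^2]$ for every $j$. This justifies the Duhamel formulas here and below.

Let $\Pi$ be the projection on $\N\le4M$ and $\mathcal D=\G_t-i\partial_t-\zeta_t-\mathcal E_t$. By Lemma~\ref{resid}, $\mathcal D\Theta_M=[\mathcal D,\Pi]\Theta$. Only the monomials which change $\N$ contribute to the commutator, and they act only on the $\phi_j$ with $M-3\le j\le M+1$. By Lemmas~\ref{sizes} and \ref{resid}, their kernels are $\preceq\hbar^{-1/2}$. Lemma~\ref{decay} then gives $\|\mathcal D\Theta_M\|\preceq\hbar^{1/2}\|\Theta_M\|$. Also $\|\mathcal E_t\Theta_M\|\preceq\delta\|\Theta_M\|$.

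Thus $\|e_t\|\le\epsilon\|\Psi_t^\app\|$ with $\epsilon\preceq\delta$. Since $\Psi^\app_0=\Psi_0$ and $e^{-it\L}$ is unitary,
$$
\|\Psi_t-\Psi_t^\app\|\le\epsilon\int_0^t\big(1+\|\Psi_\tau-\Psi_\tau^\app\|\big)\,d\tau .
$$
By Gronwall's lemma and (\ref{small}), the error is $\preceq\delta$ and $\|\Xi_t\|\le2$.

Finally, $b_x\phi_j$ is obtained from $\phi_{j-1}$ by a cubic creation monomial with kernel $\kappa$, one leg being fixed at $x$. Since $\|\kappa\|_{2,r}\preceq1$ and $M\preceq1$, this gives the last bound.
\fin

\noindent{\bf Proof of Thm.~\ref{main}.}
We begin with (\ref{field}). Let $\bb=\ba\otimes1$. If $\Xi$ has $\preceq1$ quanta, then (\ref{bog}), $\|u\|\le Cs\le C\sqrt N$ and $\|v\|_2=\sqrt N$ give $\|\bb\,\T_t\Xi\|\preceq\sqrt N\|\Xi\|$. The vector $\T_t^*e_t$ has at most $4M+4$ quanta, so $\|\bb\,e_t\|\preceq\delta\sqrt N$. The operator $\bb^*\bb$ commutes with $\L$, and Duhamel's formula yields
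\begin{equation}\label{berr}
\|\bb(\Psi_t-\Psi_t^\app)\|\preceq\delta\sqrt N .
\end{equation}
Set $Y_t=U_t^*\bb\,\Psi_t^\app$. The commutation relations give
\begin{equation}\label{yeq}
(\L-i\partial_t)Y_t=U_t^*\Big(\bb\,e_t-\frac1\hbar\big(\hat\Phi(x)-\Phi_t(x)\big)b_x\Psi_t^\app\Big),\qquad\hat\Phi(x)=\frac1N\,d_b[V_x],
\end{equation}
where $V_x=V(x-\cdot)$. By (\ref{bog}) and Lemma~\ref{symb},
$$
\T_t^*\big(\hat\Phi(x)-\Phi_t(x)\big)\T_t=O(\hbar^2)+\frac1N\Big(B^*[uV_xv]+B[vV_xu]+d_c[vV_xv]+d_b[uV_xu]\Big).
$$
One has $\|V_xv\|_2^2=\int V_x(y)^2\gamma_t(y,y)\,dy\le CN$. So the first three kernels have Hilbert--Schmidt norm at most $Cs\sqrt N$, uniformly in $x$. For the fourth one, Hardy's inequality gives $\|uV_xu\la p\ra^{-1}\|\le Cs^2/\hbar$.

This operator acts on $\Xi'_x=(ub+vc^*)_x\,\U_t\Xi_t$, which has at most $4M+1$ quanta. Annihilating a $b$-quantum or creating a $c$-quantum adds no kinetic energy to the $b$-quanta. Hence Prop.~\ref{norm} and Lemma~\ref{symb} give
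$$
\int\Big(\|\Xi_x'\|^2+\|d_b[\la p\ra^2]^{1/2}\Xi_x'\|^2\Big)dx\preceq N .
$$
The right-hand side of (\ref{yeq}) therefore has norm
$$
\preceq\sqrt N\Big(\delta+\hbar+\frac s{\sqrt N\hbar}+\frac{s^2}{N\hbar^2}\Big)\preceq\delta\sqrt N .
$$
By Duhamel's formula, $\|Y_t-e^{-it\L}\bb\Psi_0\|\preceq\delta\sqrt N$. Together with (\ref{berr}), this gives
$$
\big\|\big(e^{it\L}\bb\,e^{-it\L}-U_t\bb\big)\Psi_0\big\|\preceq\delta\sqrt N .
$$
The operator in parentheses is $(\ba(t)-U_t\ba)\otimes1$, and $\Psi_0$ purifies $\varrho$. This proves (\ref{field}).

For (\ref{conc}), let $O=N^{-1}(d_b[A]-\Tr[A\gamma_t])$. As above,
$$
\T_t^*O\,\T_t=\frac1N\big(B^*[uAv]+B[vAu]+d_c[vAv]+d_b[uAu]\big),
$$
so $\|O\Psi_t^\app\|\preceq s/\sqrt N\preceq\hbar\delta$. Let $\chi$ be the projection on $\bb^*\bb\le2N$. It commutes with $O$, and
$$
|O|\chi\le3,\qquad|O|(1-\chi)\le3(N^{-1}\bb^*\bb-1)^2 .
$$
The expectation of the last operator is conserved. At $t=0$ it equals $3N^{-2}\Tr[\gamma_0+\gamma_0^2]\le Cs^2/N$. Consequently
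$$
\la\Psi_t,|O|\Psi_t\ra\le\frac{Cs^2}N+2\la\Psi_t^\app,|O|\Psi_t^\app\ra+6\|\Psi_t-\Psi_t^\app\|^2\preceq\delta^2 .
$$
Finally, $\|N^{-1}\gamma_t-(2\pi\hbar)^3\Op(f_t)\|_1\le C\hbar^2$ by Lemma~\ref{symb}, because an element of $\Op S(\la X\ra^{-2m})$ is a product of two elements of $\Op S(\la X\ra^{-m})$. This proves (\ref{conc}).
\fin

\section{Examples}
\underline{\bf Models:}

\noindent
M1) \emph{Degenerate gas.} Keep $n$ fixed, so that $\hbar$ is proportional to $N^{-1/3}$. Let $nf_0=(e^{\beta(|X|^2/2-\mu)}-1)^{-1}$ with $\mu<0$ and $\int f_0=1$. This is the Bose--Einstein distribution of a gas released from a harmonic trap. The function $\sigma_0$ is Schwartz, and the error in Thm.~\ref{main} is $N^{-1/3}$ up to logarithms.

\noindent
M2) \emph{Highly occupied gas.} Take $V=-1/|x|$ and $N=\hbar^{-\kappa_0}$ for any exponent $\kappa_0>3$. Let $\sigma_0=q\,\la X\ra^{-m}$, with $q\in S(1)$ bounded below and $m$ large. Corollary~\ref{cond} then derives the gravitational Vlasov--Poisson equation from the many-body evolution of a single random-wave condensate.

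\bigskip
\noindent
\underline{\bf States:}

\noindent
1) Thm.~\ref{main} holds for every state $\varrho'\le C'\varrho$, with the constant multiplied by $C'$.

\noindent
2) The state $\varrho$ commutes with the number operator. It is therefore also the average of the Hermite states $(\varphi/\|\varphi\|)^{\otimes j}$, where $\varphi$ has law $\mu_\hbar$ and $j$ is a Poisson variable with mean $N\|\varphi\|^2$. Both bounds hold on average for these states. In particular, by (\ref{field}), the mean number of particles outside the mode $U_t\varphi$ is at most $C\Lambda^{c_0}\delta^2N$.

\noindent
3) The state $\varrho$ is also a mixture of symmetrized products of eigenfunctions of $\gamma_0$, with independent geometric occupation numbers. The theorem thus covers typical fragmented states of this kind.

\end{document}
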